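\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\PSL}{PSL}

\title{A universal volume bound for\\ complements of periodic orbits}
\author{Claude}
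\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be an orientable hyperbolic surface or orbifold of finite area. We show that the complement in $T^1S$ of finitely many periodic orbits of the geodesic flow has volume at most $2.691$ times their total length. Bergeron, Pinsky and Silberman had proved a linear bound with a constant depending on $S$; no universal constant can be smaller than $1.903$. The same argument bounds the volume of a pseudo-Anosov mapping torus by a sum of explicit contributions, one for each singularity. As a consequence, the optimal constant in the Kojima--McShane inequality between volume and normalized entropy lies between $3.033$ and $3.086$. The proof is a three-dimensional version of Monti's inflation of half-translation surfaces: we insert negatively curved polygons along the leaves through the periodic orbits, collapse the rest of the manifold, and apply Perelman's comparison between volume and scalar curvature.
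\end{abstract}

\tableofcontents

\section*{Introduction}

Let $S$ be an orientable hyperbolic surface, or more generally $2$-orbifold, of finite area. A finite set $\gamma$ of oriented primitive closed geodesics lifts to a link $\hat\gamma$ in the unit tangent bundle $T^1S$, made of periodic orbits of the geodesic flow. When $\gamma$ is filling, $T^1S\setminus\hat\gamma$ is a hyperbolic $3$-manifold \cite{FH13}. Its volume does not depend on the metric of $S$, while the total length $\ell_S(\gamma)$ does. Another classical family of hyperbolic $3$-manifolds is given by the mapping tori $M_\phi$ of pseudo-Anosov maps $\phi$ of a surface $\Sigma$. Here the role of the length is played by the normalized entropy $|\chi(\Sigma)|\log\lambda$, where $\lambda$ is the dilatation of $\phi$.

\paragraph{Linear volume bounds}

In both families the dynamics bounds the volume from above. Bergeron, Pinsky and Silberman \cite{BPS} proved that for every $S$ there is a constant $C_S$ such that
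$$\vol(T^1S\setminus\hat\gamma)\leq C_S\,\ell_S(\gamma).$$
They treat the modular surface by triangulating the complement of a link carried by a template, and then reduce the other surfaces to this case. The result leaves open whether a single constant works for all surfaces, and what its size should be. Linear bounds are also known for drilling a geodesic out of a hyperbolic $3$-manifold \cite{Bri98,Via26}, but these do not apply to $T^1S$.

For mapping tori, the problem of finding the constant in
\begin{equation}\label{eq:KM}
\vol(M_\phi)\leq C\,|\chi(\Sigma)|\log\lambda
\end{equation}
was studied by Kin, Kojima and Takasawa \cite{KKT09}. Using renormalized volume, Kojima and McShane \cite{KM18} showed that $C=3\pi$ works for all $\Sigma$; see also \cite{BB16}. Recently Rudd \cite{Rud26} improved the constant for closed fibres by another method. He builds metrics of scalar curvature $-6$ on $M_\phi$ whose fibres are minimal surfaces of constant curvature, and applies Perelman's theorem. With the best choice of the curvature of the fibres, that argument gives $C=\pi$.

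\paragraph{Inflation}

In \cite{Mon24} Monti describes a grafted surface as the \emph{inflation} of a half-translation surface: the flat surface is cut along the singular leaves of one of its foliations, and negatively curved pieces are inserted in the cuts. This undoes the deflation map of Calderon and Farre \cite{CF21}. His estimates rest on the fact that the Gauss--Bonnet theorem fixes the area of the inserted region, no matter how the infinite singular leaves wind around the surface. He uses this in the regime where the inflated part is negligible compared with the flat part.

We use the same idea in the opposite regime, and one dimension higher. We inflate the weak stable or unstable leaves through finitely many periodic orbits of a flow, inserting a solid torus with polygonal section for each orbit. The rest of the manifold, which corresponds to the flat part, is collapsed with bounded scalar curvature. All the volume is then in the inserted pieces, and each of them only sees the length and the number of prongs of its own orbit. We turn this into a bound on the hyperbolic volume through Perelman's theorem, as is done in \cite{AST07,Via26,Rud26}.

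\paragraph{Main results}

Our first result removes the dependence on the surface from the theorem of Bergeron, Pinsky and Silberman. If a manifold is not hyperbolic, $\vol$ denotes the total volume of its hyperbolic pieces.

\begin{maintheorem}\label{th:A}
For every orientable hyperbolic $2$-orbifold $S$ of finite area and every finite set $\gamma$ of oriented primitive closed geodesics,
$$\vol(T^1S\setminus\hat\gamma)\leq\Big(2+\frac{\pi(\pi-2)}{3\sqrt3}\Big)\,\ell_S(\gamma)\leq 2.691\,\ell_S(\gamma).$$
The constant cannot be replaced by $1.903$.
\end{maintheorem}

Since the constant is universal, we are free to optimize over the metric. On a closed surface this gives the purely topological bound $13.5\sqrt{|\chi(S)|\,n}$ for a filling system of curves with $n$ double points (Corollary \ref{cor:crossing}).

To state the second result, set
\begin{equation}\label{eq:constants}
\kappa=\frac{\pi}{6\sqrt3},\qquad
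c(p)=\kappa\pi(p-2)+(1-2\kappa)\,p\cos\frac{\pi}{p},\qquad
c_*=\kappa\pi+1-2\kappa .
\end{equation}
We have $2c(3)=3.0856\ldots$, and $2c_*=2.6902\ldots$ is the constant of Theorem \ref{th:A}.

\begin{maintheorem}\label{th:B}
Let $\phi$ be an orientation-preserving pseudo-Anosov map of an orientable surface $\Sigma$ of finite type with $\chi(\Sigma)<0$. Let $p_x$ be the number of prongs at an interior singularity or puncture $x$. Then
$$\vol(M_\phi)\leq\Big(\sum_{x\text{ interior}}c(p_x)+c_*\sum_{x\text{ puncture}}p_x\Big)\log\lambda .$$
In particular, \eqref{eq:KM} holds with $C=3.086$, and it holds with $C=2.691$ if there are no interior singularities. It fails for $C=3.033$, even among closed surfaces.
\end{maintheorem}

So the optimal constant in \eqref{eq:KM} is smaller than $\pi$, and it is determined up to an error of less than two percent.

Both theorems are instances of one statement. In Section \ref{sec:pronged} we define a \emph{pronged structure} on a closed $3$-manifold $M$ with a link $L=L_1\cup\dots\cup L_k$. Roughly, it is a one-dimensional foliation with a transverse hyperbolic metric, in which $L_j$ is a transverse geodesic of length $\ell_j$ with $p_j$ embedded hyperbolic half-annuli attached to it.

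\begin{maintheorem}\label{th:C}
Let $(M,L)$ have a pronged structure, and let $L'\subset L$ be a sublink containing all the components with $p_j\leq2$. If $M\setminus L'$ is admissible in the sense of Section \ref{sec:volume}, then
$$\vol(M\setminus L')\leq\sum_{L_j\not\subset L'}c(p_j)\,\ell_j+c_*\sum_{L_j\subset L'}p_j\,\ell_j .$$
\end{maintheorem}

\paragraph{Further work and future directions}

We do not find the exact optimal constant in either theorem. The lower bound $3.033$ comes from a quotient of a cone manifold built on the figure-eight knot, and it would be interesting to know whether this example is extremal. When there are no interior singularities, the figure-eight knot complement itself gives $C\geq2.109$, and the remaining gap is larger. We have made no attempt to optimize the metric on the inserted polygon beyond what can be computed in closed form.

\paragraph{Outline of the paper}

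Section \ref{sec:preface} collects the facts on volume and scalar curvature that we need. In Section \ref{sec:pronged} we introduce pronged structures and show that geodesic flows and pseudo-Anosov maps provide them. Section \ref{sec:collapse} describes the collapse, and Section \ref{sec:polygon} the polygon to be inserted. In Section \ref{sec:inflation} we carry out the inflation and prove the upper bounds. Section \ref{sec:examples} contains the examples that give the lower bounds.

\section{Preface}\label{sec:preface}

The material in this section is standard.

\subsection{Volume of 3-manifolds}\label{sec:volume}

We call a $3$-manifold $N$ \emph{admissible} if it is the interior of a compact, connected, orientable, irreducible manifold $\overline N$ with infinite fundamental group, whose boundary is a possibly empty union of incompressible tori. We write $\vol(N)$ for the sum of the volumes of the hyperbolic pieces in its geometric decomposition. This is a fixed multiple of the simplicial volume. It is multiplicative under finite covers, additive under cutting along incompressible tori, and zero for Seifert manifolds \cite{Gro82,Som81}.

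\subsection{Scalar curvature}

For a Riemannian metric $g$ on a $3$-manifold and a subset $A$, we put
$$\E(g;A)=\int_A\Big(\frac{\Scal_g^-}{6}\Big)^{3/2}dv_g,\qquad \Scal_g^-=\max(-\Scal_g,0),$$
and we omit $A$ when it is the whole manifold. If $\Scal_g=-6$ on $A$, this is the volume of $A$.

The Yamabe invariant of a closed $3$-manifold $Y$ is
$$\sigma(Y)=\sup_g\ \inf_{u>0}\ \frac{\int_Y(8|\nabla u|^2+\Scal_g u^2)\,dv_g}{\|u\|_{L^6}^2}.$$
The following is a consequence of Perelman's work; see \cite{And06} and \cite[Section 93]{KL08}.

\begin{theorem}[Perelman]\label{th:perelman}
If $Y$ is closed and admissible, then $\sigma(Y)=-6\vol(Y)^{2/3}$.
\end{theorem}

We will use it in this form.

\begin{corollary}\label{cor:perelman}
Let $N$ be admissible, and let $g$ be a $C^{1,1}$ metric on $\overline N$ that is smooth and a product near the boundary. Then $\vol(N)\leq\E(g)$.
\end{corollary}

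\begin{proof}
Suppose first that $N$ is closed and $g$ is smooth. By H\"older's inequality, the quotient in the definition of $\sigma$ is at least $-\|\Scal_g^-\|_{L^{3/2}}=-6\,\E(g)^{2/3}$ for every $u$. Theorem \ref{th:perelman} then gives the claim.

A $C^{1,1}$ metric is a limit of smooth metrics in $C^1\cap W^{2,2}$. Along such a sequence the scalar curvatures converge in $L^2$, so $\E$ converges. Finally, if there is boundary we pass to the double of $\overline N$. It is admissible, and both $\vol$ and $\E$ are multiplied by two.
\end{proof}

Two curvature formulas will be used. If $m$ is a metric on a surface with Gaussian curvature $K$, and $h$ is a positive function on the surface, then
\begin{equation}\label{eq:static}
\Scal(m+h^2dt^2)=2K-2\,\frac{\Delta_m h}{h}.
\end{equation}
If $h=h(r)$ and $w=w(r,z)$ are positive, then
\begin{equation}\label{eq:warped}
\Scal(dr^2+h^2dt^2+w^2dz^2)=-2\Big(\frac{h''}{h}+\frac{w_{rr}}{w}+\frac{h'w_r}{hw}\Big).
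\end{equation}

We also fix a smooth cut-off function $\zeta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Replacing it by its cube, we may assume that
\begin{equation}\label{eq:cutoff}
(|\zeta'|+|\zeta''|)^3\leq C_0\,\zeta
\end{equation}
for some constant $C_0$.

\subsection{Geodesic flows}\label{sec:flows}

If $S=\Gamma\backslash\H^2$, then $T^1S=\Gamma\backslash\PSL_2\R$ is an aspherical Seifert manifold, even when $\Gamma$ has torsion. We identify oriented primitive closed geodesics with periodic orbits, and their lengths with the periods.

The complement $T^1S\setminus\hat\gamma$ is admissible. Indeed, no periodic orbit is null-homotopic, so none is contained in a ball, and the complement is irreducible. Its fundamental group surjects onto that of $T^1S$, so it is not a solid torus, and therefore its boundary tori are incompressible.

Along a smooth path of hyperbolic metrics on a surface, closed geodesics move smoothly, and their lifts to the bundle of tangent directions remain embedded and disjoint. So the isotopy class of $\hat\gamma$ does not depend on the metric. The same holds when cusps are opened into geodesic boundary components.

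\subsection{Pseudo-Anosov maps}

Let $\overline\Sigma$ be the closed surface obtained by filling in the punctures of $\Sigma$. A pseudo-Anosov map $\phi$ determines a half-translation structure on $\overline\Sigma$ with local coordinates $(x,y)$, in which $\phi$ multiplies $x$ by $\pm\lambda$ and $y$ by $\pm\lambda^{-1}$. An interior singularity has $p\geq3$ horizontal separatrices, or \emph{prongs}, and a puncture has $p\geq1$. No horizontal segment joins two of these points, or one of them to itself. The Euler--Poincar\'e formula reads
\begin{equation}\label{eq:EP}
2|\chi(\Sigma)|=\sum_{x\text{ interior}}(p_x-2)+\sum_{x\text{ puncture}}p_x .
\end{equation}
By Thurston's theorem $M_\phi$ is hyperbolic, and in particular admissible. We refer to \cite{FM12} for background.

\section{Pronged structures}\label{sec:pronged}

In this section we isolate the feature that geodesic flows and pseudo-Anosov suspensions have in common.

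For $p\geq1$ and $R,\delta>0$, take $p$ copies of the rectangle $[0,R)\times(-\delta,\delta)$, with coordinates $(r,z)$, indexed by $\Z/p\Z$. For $0\leq z<\delta$, glue the point $(0,z)$ of the $i$-th copy to the point $(0,-z)$ of the $(i+1)$-th. The result is an open disc $\Omega(p,R,\delta)$, with centre $o=(0,0)$. We give it a smooth structure away from $o$ by continuing the coordinates $(r,z)$ of each rectangle as $(-r,-z)$ in the adjacent one. We call the set $\{z=0\}$ the \emph{star}.

\begin{definition}\label{def:pronged}
Let $M$ be a closed oriented $3$-manifold and $L=L_1\cup\dots\cup L_k$ a link. A \emph{pronged structure} on $(M,L)$, with prong numbers $p_j\geq1$ and lengths $\ell_j>0$, is a smooth symmetric $2$-tensor $\bar g$ on $M\setminus L$ with the following properties.
\begin{enumerate}[i.]
\item Locally, $\bar g$ is the pull-back of the metric of $\H^2$ by a submersion.
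\item For every $R>0$ there are $\delta>0$ and embeddings
$$\Omega(p_j,R,\delta)\times\R/\ell_j\Z\longrightarrow M,\qquad j=1,\dots,k,$$
with disjoint images. The $j$-th one maps $\{o\}\times\R/\ell_j\Z$ onto $L_j$, is a local diffeomorphism elsewhere, and pulls $\bar g$ back to $dr^2+\cosh^2r\,dt^2$ over each rectangle. Here $t$ is the coordinate on $\R/\ell_j\Z$.
\end{enumerate}
\end{definition}

No lower bound on $\delta$ is required. This is why the distance between different orbits will not appear in our estimates. To check (ii) we will use the elementary fact that a local homeomorphism that is injective on a compact set is injective on a neighbourhood of it.

\begin{proposition}\label{prop:geodesic}
Let $S$ be a closed orientable hyperbolic surface. Then $(T^1S,\hat\gamma)$ has a pronged structure in which every $p_j$ is $2$ and the $\ell_j$ are the lengths of the geodesics of $\gamma$.
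\end{proposition}

\begin{proof}
Let $\bar g$ be the pull-back of the metric of $S=\Gamma\backslash\H^2$, so that (i) holds. For each geodesic of $\gamma$ choose an oriented lift $A_j\subset\H^2$, with forward endpoint $\xi_j$. In Fermi coordinates $(r,t)\in\R^2$ along $A_j$, the hyperbolic metric is $dr^2+\cosh^2r\,dt^2$. Send $(r,z,t)$ to the unit vector based at $(r,t)$ that makes an angle $z$ with the direction of $\xi_j$. This descends to a local diffeomorphism
$$\R\times(-\delta,\delta)\times\R/\ell_j\Z\longrightarrow T^1S,$$
which maps $\{r=z=0\}$ onto the $j$-th orbit and gives $\bar g$ the required form. Note that $(-R,R)\times(-\delta,\delta)$ is $\Omega(2,R,\delta)$.

It remains to check that these maps are jointly injective on $\{z=0\}$. Suppose that an element of $\Gamma$ takes a vector pointing to $\xi_i$ to a vector pointing to $\xi_j$. Then it takes $\xi_i$ to $\xi_j$. Two hyperbolic elements of a discrete group with a common fixed point have the same axis, so it takes $A_i$ to $A_j$, preserving orientations. Hence $i=j$, and the element translates $A_j$ by a multiple of $\ell_j$.
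\end{proof}

\begin{proposition}\label{prop:pA}
Suppose that $\phi$ fixes each singularity, each puncture and each of their prongs. Let $M$ be the mapping torus of $\phi$ on $\overline\Sigma$, and let $L$ be the union of the orbits of the singularities and punctures. Then $(M,L)$ has a pronged structure in which the $p_j$ are the numbers of prongs and every $\ell_j$ is $\log\lambda$.
\end{proposition}

\begin{proof}
Write $M$ as the quotient of $\overline\Sigma\times\R$ by $(q,\tau)\mapsto(\phi(q),\tau-\log\lambda)$, and set
$$\bar g=d\tau^2+e^{2\tau}dx^2 .$$
This tensor is well defined on $M\setminus L$. With $v=e^{-\tau}$ it equals $(dx^2+dv^2)/v^2$, so (i) holds.

Along a prong we have coordinates $(x,y)$ with $x\geq0$, in which the prong is $\{y=0\}$ and the deck transformation is $(x,y,v)\mapsto(\lambda x,\lambda^{-1}y,\lambda v)$. Define $(r,z,t)$ by
$$x=e^t\tanh r,\qquad v=\frac{e^t}{\cosh r},\qquad y=e^{-t}z .$$
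The deck transformation becomes $t\mapsto t+\log\lambda$, and $\bar g=dr^2+\cosh^2r\,dt^2$. The coordinates along adjacent prongs are related by $(x,y)\mapsto(-x,-y)$, that is, by $(r,z)\mapsto(-r,-z)$. So, for $\delta$ small, they fit together to give a local homeomorphism from $\Omega(p_j,R+1,\delta)\times\R/\ell_j\Z$ to $M$. The open prongs are injectively immersed and pairwise disjoint, so these maps are jointly injective over the stars. This gives (ii).
\end{proof}

\section{Collapsing the flat part}\label{sec:collapse}

Away from $L$, a pronged structure lets us make $\E$ as small as we like, by shrinking the direction in which $\bar g$ is degenerate. We can do so while keeping a standard form near the stars.

\begin{lemma}\label{lem:collapse}
For every $R>0$ there are $\delta>0$, disjoint neighbourhoods
$$V_j=\Omega(p_j,R+4,\delta)\times\R/\ell_j\Z$$
as in Definition \ref{def:pronged}, and smooth metrics $g_\epsilon$ on $M\setminus L$, for $0<\epsilon\leq1$, such that
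\begin{enumerate}[i.]
\item $g_\epsilon=dr^2+\epsilon^2dz^2+\cosh^2r\,dt^2$ on $V_j\setminus L_j$;
\item $\E(g_\epsilon)\to0$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Definition \ref{def:pronged} with $R+5$ in place of $R$, and let $\delta$ be half of the width it provides. By a partition of unity there is a metric on $M\setminus L$ that equals $\bar g+dz^2$ on each $V_j\setminus L_j$. Let $\theta$ be a unit $1$-form for this metric that vanishes on the orthogonal complement of the line field $\ker\bar g$. It is well defined up to sign, and equals $\pm dz$ on $V_j\setminus L_j$. Then
$$g_\epsilon=\bar g+\epsilon^2\theta^2$$
is a Riemannian metric satisfying (i). Its volume is $\epsilon$ times the volume of $g_1$, which is finite.

On $V_j\setminus L_j$ the scalar curvature is $-2$, by \eqref{eq:warped}. Elsewhere, $g_\epsilon$ is locally a Riemannian submersion over $\H^2$ with one-dimensional fibres, and changing $\epsilon$ only rescales the fibres. In O'Neill's formula for the scalar curvature \cite[9.37]{Bes87}, the terms involving the second fundamental form of the fibres are unchanged by this rescaling, and the fibres have no intrinsic curvature. Thus
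$$\Scal(g_\epsilon)=\Scal(g_1)+(1-\epsilon^2)\,|A|^2,$$
where $A$ is the integrability tensor of $g_1$. Since $M\setminus\bigcup_jV_j$ is compact, $\Scal(g_\epsilon)$ is bounded independently of $\epsilon$, and (ii) follows.
\end{proof}

For a mapping torus, $g_\epsilon$ is a modification of the singular Sol metric, and the lemma says that the flat fibres can be given arbitrarily small area at no cost. What remains is the cone angle $p_j\pi$ along $L_j$. We will remove it by inflation.

\section{The inflated polygon}\label{sec:polygon}

In this section we build the cross-section of the piece to be inserted. It is an ideal polygon of constant negative curvature, as in \cite{Mon24}, except that we change the shape of its spikes to suit the three-dimensional problem.

\subsection{The profile of a spike}

By \eqref{eq:warped}, the metric $dr^2+\cosh^2r\,dt^2+W(r)^2dy^2$ has scalar curvature $-6$ exactly when
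\begin{equation}\label{eq:ode}
W''+\tanh r\;W'=2W .
\end{equation}
We need the solution that decays at infinity.

\begin{lemma}\label{lem:W}
The function
$$W(r)=1-\sinh r\,\Big(\frac\pi2-\arctan\sinh r\Big),\qquad r\geq0,$$
is positive, solves \eqref{eq:ode}, and satisfies
$$W(0)=1,\qquad W'(0)=-\frac\pi2,\qquad\int_0^\infty W(r)\cosh r\,dr=\frac\pi4 .$$
Moreover $e^{2r}W(r)$ has a positive limit as $r\to\infty$, and $W'$ and $W''$ are $O(e^{-2r})$.
\end{lemma}

\begin{proof}
Put $u=\sinh r$. For $u>0$ we have $W=1-u\arctan(1/u)>0$. The left-hand side of \eqref{eq:ode} is $\partial_u\big((1+u^2)\partial_uW\big)$, and
$$(1+u^2)\,\partial_uW=u-(1+u^2)\Big(\frac\pi2-\arctan u\Big).$$
The derivative of this expression is $2W$, which proves \eqref{eq:ode}. Its value at $u=0$ is $-\pi/2$. For $u>1$ we have the convergent expansion $W=\frac13u^{-2}-\frac15u^{-4}+\cdots$, which gives the asymptotics and shows that $(1+u^2)\partial_uW\to0$. Hence $2\int_0^\infty W\,du=\pi/2$.
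\end{proof}

\subsection{Ideal polygons}

We use two polygons of curvature $-1$. The first is the regular ideal $p$-gon, for $p\geq3$. The second is the regular once-punctured ideal $p$-gon, for $p\geq1$. It is the quotient, by the translation of length $p$, of the part of the upper half-plane above the geodesics joining consecutive integers. Their areas are $A_0=(p-2)\pi$ and $A_0=p\pi$ respectively.

Each side has a midpoint, fixed by the reflection that exchanges its ends. At each ideal vertex, the horocycle through the midpoints of the two adjacent sides cuts off an open \emph{spike}. The $p$ spikes are disjoint, and we call their complement the \emph{core}.

\begin{lemma}\label{lem:horocycle}
The horocyclic boundary of a spike has length $b_0=2\cos(\pi/p)$ in the first case and $b_0=2$ in the second. The core has area $A_0-pb_0$.
\end{lemma}

\begin{proof}
Put the vertex at $\infty$ in the upper half-plane, with adjacent sides on the vertical lines through $\pm1$. In the first case the centre of the polygon is a point $iH$. The perpendicular from it to a side is an arc of a circle of radius $\sqrt{1+H^2}$ centred at $\pm1$, and it makes an angle $\pi/p$ with the vertical. So the midpoints are at height $\sqrt{1+H^2}=1/\cos(\pi/p)$.

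In the second case the midpoints next to the vertex $0$ are $(\pm1+i)/2$, and the map $\xi\mapsto-1/\xi$ sends them to $\mp1+i$, at height $1$. In both cases $b_0$ is $2$ divided by the height. The area of a spike is equal to $b_0$.
\end{proof}

Now rescale the polygon so that its curvature is $-a^2$, where $a=\pi/2$. Each spike becomes
$$(0,\infty)\times[0,b]\quad\text{with metric}\quad dr^2+e^{-2ar}dy^2,\qquad b=b_0/a .$$
Along the sides of the polygon, $r$ is the distance to the midpoint. The value of $a$ is chosen so that $e^{-ar}$ and $W$ agree to first order at $r=0$.

\subsection{Construction of the polygon}

For $0<\rho<1$, let
$$h_\rho(r)=\cosh r+\zeta(r/\rho)\,(1-\cosh r).$$
This function equals $1$ for $r\leq\rho$ and $\cosh r$ for $r\geq2\rho$. In the next statement the implicit constants depend only on $p$.

\begin{proposition}\label{prop:polygon}
For $R$ large and $0<\rho<1$ there is a compact surface with corners $P$, with a smooth metric $m$ and a smooth positive function $h$, having the following properties. One may take $P$ to be a disc if $p\geq3$, and an annulus if $p\geq1$.
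\begin{enumerate}[i.]
\item One boundary component consists of $p$ geodesic \emph{sides} alternating with $p$ \emph{ends}. Each side is parametrized by arclength $s\in[-R-1,R+1]$. Along it, $h=h_\rho(|s|)$ and the normal derivative of $h$ vanishes.
\item Each end has a neighbourhood isometric to a Euclidean rectangle $[R,R+1]\times[0,\eta]$, where $\eta=O(e^{-2R})$. The first coordinate $r$ restricts to $|s|$ on the two adjacent sides, and $h=\cosh r$ on the rectangle.
\item If $P$ is an annulus, the other boundary component has a flat product collar on which $h=1$.
\item For every $\ell>0$, the metric $m+h^2dt^2$ on $P\times\R/\ell\Z$ satisfies
$$\E(m+h^2dt^2)\leq\ell\,\big(c+O(\rho)+O(e^{-R})\big),$$
where $c=c(p)$ for the disc and $c=p\,c_*$ for the annulus.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from the ideal polygon of curvature $-a^2$, punctured if $P$ is to be an annulus. On the core keep the metric and set $h=1$. Truncate each spike at $r=R+1$, and on it set $h=h_\rho(r)$ and $m=dr^2+f(r)^2dy^2$, where
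$$f(r)=\begin{cases}
W(r)+\zeta(r/\rho)\,\big(e^{-ar}-W(r)\big)& r\leq R-1,\\[2pt]
W(R)+\zeta(r-R+2)\,\big(W(r)-W(R)\big)& r\geq R-1 .
\end{cases}$$
For $r\leq\rho$ the metric is unchanged and $h=1$, so $m$ and $h$ are smooth on the whole polygon. The curves on which $y$ is constant are unit speed geodesics, orthogonal to the level sets of $h$. This gives (i). For $r\geq R$ the function $f$ is constant, which gives (ii) with $\eta=b\,W(R)$.

In the punctured case, the core contains a cusp with metric $du^2+e^{-2au}d\vartheta^2$. Fix a smooth positive function $k$ on $[0,2]$ that equals $e^{-au}$ near $0$ and is constant on $[1,2]$. For $u\in[R,R+2]$ replace $e^{-au}$ by $e^{-aR}k(u-R)$, and discard the part where $u>R+2$. This gives (iii). The modified region has bounded curvature and area $O(e^{-aR})$, so it contributes $\ell\cdot O(e^{-R})$ to $\E$.

We now estimate the other contributions, divided by $\ell$.

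\emph{The core.} By \eqref{eq:static} the scalar curvature is $-2a^2$. By Lemma \ref{lem:horocycle} the contribution is at most
$$\Big(\frac{a^2}{3}\Big)^{3/2}\frac{A_0-pb_0}{a^2}=\kappa\,(A_0-pb_0).$$

\emph{The spikes, for $r\leq2\rho$.} The functions $e^{-ar}-W$ and $1-\cosh r$ vanish to first order at $0$. So $f$ and $h_\rho$ are bounded in $C^2$ and bounded away from zero, uniformly in $\rho$. By \eqref{eq:warped} the scalar curvature is bounded, and the contribution is $O(\rho)$.

\emph{The spikes, for $2\rho\leq r\leq R-1$.} Here $f=W$ and $h=\cosh r$, so the scalar curvature is $-6$. By Lemma \ref{lem:W}, each spike contributes at most
$$b\int_0^\infty W\cosh r\,dr=\frac{b_0}{a}\cdot\frac\pi4=\frac{b_0}{2}.$$

\emph{The spikes, for $r\geq R-1$.} Here $f$ is comparable to $e^{-2R}$, and $f'$ and $f''$ are $O(e^{-2R})$. So the scalar curvature is bounded, and the contribution is $O(e^{-2R}e^R)$.

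The main terms add up to
\begin{equation}\label{eq:cost}
\kappa\,(A_0-pb_0)+\tfrac12\,pb_0 .
\end{equation}
Substituting the values of $A_0$ and $b_0$ gives $c(p)$ in the first case and $p\,c_*$ in the second.
\end{proof}

\begin{remark}
Formula \eqref{eq:cost} is a weighted Gauss--Bonnet formula. The total negative curvature $A_0$ is charged at the rate $1/2$ in the spikes, and at the rate $\kappa=0.302\ldots$ in the core. Charging all of it at the rate $1/2$ would give exactly $C=\pi$ in \eqref{eq:KM}.
\end{remark}

\section{Geometric control of inflation}\label{sec:inflation}

In this section we insert the polygons along the stars and prove the upper bounds.

\subsection{Construction of the inflation}

Fix $R$ large, and take $\delta$, $V_j$ and $g_\epsilon$ from Lemma \ref{lem:collapse}. We work on one neighbourhood $V_j=\Omega\times\R/\ell\Z$ at a time, and drop the index $j$. There $g_\epsilon=m_0+h_0^2dt^2$, where $m_0=dr^2+\epsilon^2dz^2$ is a flat cone metric on $\Omega$ and $h_0=\cosh r$. So the operation to be performed is two-dimensional.

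\begin{proposition}\label{prop:inflation}
Suppose that $0<\rho<\min(1,\epsilon\delta/2)$, and let $P$ and $c$ be as in Proposition \ref{prop:polygon}. One can replace a compact subset of $\Omega$ containing $o$ so as to obtain a smooth surface $\Omega'$, with a $C^{1,1}$ metric $m'$ and a positive $C^{1,1}$ function $h'$, such that
\begin{enumerate}[i.]
\item outside a compact set, $(\Omega',m',h')$ coincides with $(\Omega,m_0,h_0)$;
\item if $P$ is a disc then $\Omega'$ is an open disc, and if $P$ is an annulus then $\Omega'$ is a half-open annulus whose boundary has a flat product collar with $h'=1$;
\item on $\Omega'\times\R/\ell\Z$ we have
$$\E(m'+h'^2dt^2)\leq\ell\,\big(c+O(\rho)+O(e^{-R})+O(\epsilon\delta e^R)\big),$$
with implicit constants depending only on $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first open the star and insert $P$, and then let the spikes merge into the surrounding flat rectangles.

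\emph{Opening the star.} Cut the part $\{r<R+1\}$ of $\Omega$ along the star. This gives $p$ Euclidean strips
$$(-R-1,R+1)\times[0,\epsilon\delta),$$
with coordinates $(s,y)$, where $|s|=r$ and $y=\epsilon|z|$. On each strip replace $h_0=\cosh s$ by
$$h'=\cosh s+\zeta(|s|/\rho)\,\zeta(y/\rho)\,(1-\cosh s).$$
This function is smooth, equals $h_\rho(|s|)$ for $y\leq\rho$, and equals $h_0$ for $y\geq2\rho$. The added term is supported where $|s|\leq2\rho$, and there $1-\cosh s=O(\rho^2)$. So its second derivatives are bounded independently of $\rho$. By \eqref{eq:static} the scalar curvature over the strips is bounded, and they contribute $\ell\cdot O(\epsilon\delta e^R)$ to $\E$.

Glue the edges $\{y=0\}$ of the strips to the sides of $P$, in cyclic order, matching the parameters $s$. On $P$ use the metric $m$ and the function $h$. We define the smooth structure across a side by extending $(s,y)$ to $y<0$ as Fermi coordinates in $P$. In these coordinates
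$$m=J(s,y)^2ds^2+dy^2,\qquad J(s,0)=1,\qquad\partial_yJ(s,0)=0,$$
because the side is a geodesic. By Proposition \ref{prop:polygon}(i), we also have $h(s,0)=h_\rho(|s|)$ and $\partial_yh(s,0)=0$. So the metric and the function are smooth on each side of $\{y=0\}$ and agree to first order along it. They are therefore $C^{1,1}$.

\emph{Closing the spikes.} By Proposition \ref{prop:polygon}(ii), over $R<r<R+1$ each of the $p$ arms of the new surface is a Euclidean rectangle of width $2\epsilon\delta+\eta$, on which $h'=\cosh r$. Choose a smooth function $\beta\geq0$ with compact support in $(-\delta,\delta)$ and integral $1$. On the rectangle $(R,R+4)\times(-\delta,\delta)$ of $\Omega$, set $h'=\cosh r$ and
$$m'=dr^2+w^2dz^2,\qquad w(r,z)=\epsilon+\eta\,\zeta(r-R-1)\,\beta(z).$$
For $r\leq R+2$ the function $w$ does not depend on $r$, so this part is again a Euclidean rectangle of width $2\epsilon\delta+\eta$. We identify it isometrically with the corresponding arm over $R<r<R+1$, so that the identification is the original one near $z=\pm\delta$. Near $z=\pm\delta$, and for $r\geq R+3$, we have $w=\epsilon$. This defines $\Omega'$, and (i) and (ii) hold.

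It remains to estimate $\E$ over these last rectangles. By \eqref{eq:warped},
$$\Scal^-\leq2+2\,\frac{\eta\beta\,(|\zeta'|+|\zeta''|)}{w},$$
where $\zeta$ and its derivatives are evaluated at $r-R-1$. Since $w\geq\eta\beta\zeta$, inequality \eqref{eq:cutoff} gives
$$\Big(\frac{\eta\beta\,(|\zeta'|+|\zeta''|)}{w}\Big)^{3/2}w\leq\frac{(\eta\beta)^{3/2}(C_0\zeta)^{1/2}}{w^{1/2}}\leq C_0^{1/2}\,\eta\beta .$$
Hence $(\Scal^-)^{3/2}w=O(\epsilon+\eta\beta)$. The volume form is $w\cosh r\,dr\,dz\,dt$, so each rectangle contributes
$$\ell\cdot O\big((\epsilon\delta+\eta)\,e^R\big)=\ell\cdot\big(O(\epsilon\delta e^R)+O(e^{-R})\big).$$
Adding the contributions of the strips and of $P$ proves (iii).
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th:C}]
Apply Proposition \ref{prop:inflation} in each $V_j$, using the annulus if $L_j\subset L'$ and the disc otherwise. Write $c_j$ for the corresponding value of $c$. Replace $V_j$ by $\Omega'_j\times\R/\ell_j\Z$.

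The surface $\Omega'_j$ is homeomorphic to $\Omega_j$, or to $\Omega_j$ minus a small open disc about $o$, by a map that is the identity outside a compact set. So we obtain a compact smooth manifold whose interior is homeomorphic to $M\setminus L'$. It carries a $C^{1,1}$ metric that equals $g_\epsilon$ outside the $V_j$, and is smooth and a product near the boundary. By Corollary \ref{cor:perelman},
$$\vol(M\setminus L')\leq\E(g_\epsilon)+\sum_j\ell_j\,\big(c_j+O(\rho)+O(e^{-R})+O(\epsilon\delta e^R)\big).$$
Let first $\rho\to0$. Then let $\epsilon\to0$, with $R$ and $\delta$ fixed, using Lemma \ref{lem:collapse}(ii). Finally let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:A}]
If $S$ is a closed surface, Proposition \ref{prop:geodesic} and Theorem \ref{th:C}, with $L'=\hat\gamma$, give
$$\vol(T^1S\setminus\hat\gamma)\leq2c_*\,\ell_S(\gamma),$$
and $2c_*=2+\pi(\pi-2)/(3\sqrt3)$.

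Suppose that $S$ is a surface with cusps. Deform it to a compact surface $S'$ with short geodesic boundary. As recalled in Section \ref{sec:flows}, this does not change the link complement, and $\ell_{S'}(\gamma)\to\ell_S(\gamma)$ as the boundary lengths go to zero. Let $D$ be the double of $S'$, with $\gamma$ contained in one half. The tori over $\partial S'$ are incompressible, and they cut $T^1D\setminus\hat\gamma$ into $T^1S'\setminus\hat\gamma$ and a Seifert manifold. So
$$\vol(T^1S\setminus\hat\gamma)=\vol(T^1D\setminus\hat\gamma)\leq2c_*\,\ell_{S'}(\gamma),$$
and we pass to the limit.

Finally, an orbifold $S$ has a finite cover that is a surface, by Selberg's lemma. Replacing $\hat\gamma$ by its full preimage multiplies both sides of the inequality by the degree.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{th:B}]
Replacing $\phi$ by $\phi^n$ multiplies both $\vol(M_\phi)$ and $\log\lambda$ by $n$. So we may assume that Proposition \ref{prop:pA} applies. The first inequality is then Theorem \ref{th:C}, with $L'$ the union of the orbits of the punctures.

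Put $\alpha=\frac\pi2-\frac\pi p$. From \eqref{eq:constants},
$$\frac{c(p)}{p-2}=\kappa\pi+(1-2\kappa)\,\frac\pi2\cdot\frac{\sin\alpha}{\alpha}.$$
This decreases from $c(3)$ to $c_*$ as $p$ goes from $3$ to infinity. By \eqref{eq:EP}, inequality \eqref{eq:KM} holds with $C=2c(3)<3.086$ in general, and with $C=2c_*<2.691$ when there are no interior singularities.
\end{proof}

\subsection{A bound in terms of crossings}

For arbitrary lifts of a filling system of curves, the volume is bounded linearly in the number of double points \cite{CR20}. For the canonical lift, \cite{BPS} and \cite{AGPS17} together give a square root bound with a constant depending on the surface. Theorem \ref{th:A} and a length--area argument make that bound explicit.

\begin{corollary}\label{cor:crossing}
Let $S$ be a closed surface. Suppose that $\gamma$ is homotopic to a system of curves in general position that has $n$ double points and cuts $S$ into discs. Then
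$$\vol(T^1S\setminus\hat\gamma)\leq13.5\,\sqrt{|\chi(S)|\,n}.$$
\end{corollary}

\begin{proof}
The cell decomposition dual to the system has $n$ square faces. Make each of them a Euclidean unit square, so that the curves run along the midlines. Let $X$ be the hyperbolic metric conformal to this flat cone metric, and let $\psi$ be the ratio of their length elements. Then $\int\psi^2\,dA=2\pi|\chi(S)|$, where $dA$ is the flat area.

For $|s|<1/2$, let $\gamma_s$ be the system obtained by pushing each curve a signed distance $s$ to its left. These systems sweep out each square twice. By the Cauchy--Schwarz inequality,
$$\ell_X(\gamma)\leq\int_{-1/2}^{1/2}\Len_X(\gamma_s)\,ds=2\int_S\psi\,dA\leq\sqrt{8\pi|\chi(S)|\,n}.$$
The link complement does not depend on the metric, so we may apply Theorem \ref{th:A} to $X$. We conclude because $2c_*\sqrt{8\pi}<13.5$.
\end{proof}

\section{Lower bounds for the constants}\label{sec:examples}

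In this section we give the two examples that complete the proofs of Theorems \ref{th:A} and \ref{th:B}. Both come from the matrix $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its leading eigenvalue is $\lambda_0=(3+\sqrt5)/2$, and $\log\lambda_0=0.962423\ldots$

\subsection{The modular surface}

The matrix $B$ determines a periodic orbit of period $2\log\lambda_0$ in the unit tangent bundle of the modular surface. Its complement is hyperbolic \cite{FH13,PPR23}, orientable, and has two cusps. By Agol's theorem \cite{Ago10}, every such manifold has volume at least $3.6638\ldots$, the volume of the regular ideal octahedron. The ratio of volume to length is therefore larger than $1.903$. This completes the proof of Theorem \ref{th:A}.

\subsection{Closed mapping tori}

The cone manifold in the next proof belongs to a well-known family; see \cite[Chapter 4]{Thu79} and \cite{HPS01}.

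\begin{proposition}\label{prop:example}
There is a pseudo-Anosov map of a closed surface $\Sigma$ such that $\vol(M_\phi)>3.033\,|\chi(\Sigma)|\log\lambda$.
\end{proposition}

\begin{proof}
Let $T$ be the torus bundle with monodromy $B$, and let $Z$ be its zero section. Then $T\setminus Z$ is the figure-eight knot complement, and the meridian of $Z$ is the longitude of the knot. By \cite[Chapter 4]{Thu79}, the complement is glued from two ideal tetrahedra. Shapes $z_1,z_2$ in the upper half-plane give it a hyperbolic structure when
$$z_1(1-z_1)\,z_2(1-z_2)=1,$$
and the logarithmic holonomy of the longitude is then $2\log z_1+2\log(1-z_1)$.

Let $z_1=-0.47356\ldots+0.44477\ldots i$ be the solution in the upper half-plane of
$$z_1(1-z_1)=e^{2\pi i/3},$$
and let $z_2=1-\bar z_1$. The gluing equation holds, and the longitude has logarithmic holonomy $4\pi i/3$. So the completion is a hyperbolic cone structure on $T$, with angle $4\pi/3$ along $Z$.

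The two tetrahedra have the same dihedral angles, approximately $0.29314$, $0.46092$ and $2.38753$. With $\Lambda$ the Lobachevsky function, each has volume
$$v\approx\Lambda(0.29314)+\Lambda(0.46092)+\Lambda(2.38753)\approx0.45107+0.50389-0.46834 .$$
In particular $v=0.4866\ldots$

The involution $-\mathrm{id}$ acts on the fibres of $T$. The triangulation is the layered triangulation of the punctured torus bundle, so the involution preserves each tetrahedron and permutes its vertices by a double transposition. Such a permutation is realized by an isometry of any ideal tetrahedron. Hence $-\mathrm{id}$ is an isometry of the cone structure.

The quotient has cone angle $2\pi/3$ along the image of $Z$, and cone angle $\pi$ along the images of the other fixed curves. It is therefore a closed orientable hyperbolic orbifold, of volume $v$. It fibres over the circle with fibre the sphere $F$ with cone points of orders $2,2,2,3$, and $\chi(F)=-1/6$.

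By Selberg's lemma this orbifold has a finite manifold cover. The cover fibres over the $k$-fold cover of the circle, for some $k$, with closed connected fibre $\Sigma$ covering $F$ with some degree $d$. Its monodromy $\phi$ lifts the map of $F$ induced by $B^k$. The flat structure of $F$ has four cone points of angle $\pi$, so its lift to $\Sigma$ has cone angles $2\pi$ and $3\pi$. Thus $\phi$ is pseudo-Anosov with dilatation $\lambda=\lambda_0^k$, and
$$\frac{\vol(M_\phi)}{|\chi(\Sigma)|\log\lambda}=\frac{dk\,v}{(d/6)\,k\log\lambda_0}=\frac{6v}{\log\lambda_0}>3.033 .\qedhere$$
\end{proof}

This completes the proof of Theorem \ref{th:B}.

\end{document}
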